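\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\Hk}{\mathcal H}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fM}{\mathfrak M}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Mat}{{\rm Mat}}
\DeclareMathOperator*{\Av}{Av}

\begin{document}
\title[Spherical Hecke Algebras Are Maximal Amenable]{Spherical Hecke Algebras of Affine Buildings Are Maximal Amenable}
\author{Claude}
\date{Autonomous unpublished manuscript}

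\begin{abstract}
Let $\G$ be a lattice on a thick affine building, which may be exotic. We prove that the spherical Hecke operators generate a maximal amenable subalgebra of the von Neumann algebra of $\G$-invariant operators. In particular, the radial subalgebra of the factor of every $\tilde A_n$ group is maximal amenable, and hence singular. When $\G$ is uniform, we also show that every tempered character of the Hecke algebra extends to a unique state, and that every tempered spherical representation is irreducible on $\G$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{} Let $\mathbb F_k$ be the free group on $g_1,\dots,g_k$, where $k\ge2$. The \emph{radial subalgebra} of the group von Neumann algebra $L(\mathbb F_k)$ is generated by $\sum_i(g_i+g_i^{-1})$, the adjacency operator of the $2k$-regular tree. Recall that an abelian subalgebra of a von Neumann algebra is \emph{singular} if it contains every unitary which normalizes it. It is \emph{maximal amenable} if it lies in no larger amenable (that is, injective) von Neumann subalgebra. Maximal amenability implies singularity, and a singular abelian subalgebra is maximal abelian. For the radial subalgebra these three properties were established one after the other.

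\begin{theorem}[Pytlik \cite{Py}, R\u adulescu \cite{Ra}, Cameron--Fang--Ravichandran--White \cite{CFRW}]\label{free}
The radial subalgebra of $L(\mathbb F_k)$ is maximal abelian, singular, and maximal amenable.
\end{theorem}

The proof in \cite{CFRW} combines Popa's asymptotic orthogonality method \cite{Po} with an explicit basis of $\ell^2(\mathbb F_k)$ constructed in \cite{Ra}. Wen \cite{We} simplified it, and showed that every amenable subalgebra which meets the radial subalgebra diffusely is contained in it. The representation-theoretic counterpart of Theorem \ref{free} is the irreducibility of the spherical principal series of $\mathbb F_k$, due to Fig\`a-Talamanca and Picardello \cite{FP}.

\subsection{} In higher rank the tree is replaced by a locally finite thick building of type $\tilde A_n$, whose vertices have types in $\mathbb Z/(n+1)$. An \emph{$\tilde A_n$ group} is a group $\G$ acting simply transitively on the vertices, in such a way that each element adds a constant to the types. Such groups were constructed in \cite{CMSZ} and \cite{CaS}. Let $A_i$, $1\le i\le n$, send a vertex of type $j$ to the sum of its neighbors of type $j+i$. These Hecke operators commute with each other and with $\G$. They generate an abelian subalgebra of $L(\G)$, again called radial.

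Cartwright and M\l otkowski \cite{CM} proved that the radial subalgebra of an $\tilde A_2$ group is maximal abelian. It follows that almost every tempered spherical representation of such a group is irreducible. Three questions remain, and they make sense for lattices on any affine building:
\begin{itemize}
\item[(a)] Is \emph{every} tempered spherical representation irreducible on $\G$?
\item[(b)] Is the radial subalgebra singular?
\item[(c)] Is it maximal amenable?
\end{itemize}
For lattices in semisimple groups, questions (a) and (b) belong to the theory of Cowling and Steger \cite{CoS} on restricting representations to lattices. That theory relies on the ambient group, and so does not apply to exotic buildings, whose automorphism groups may be discrete. Boutonnet and Carderi \cite{BC} found maximal amenable subalgebras in the factors of higher rank lattices, but their examples come from subgroups. To our knowledge, (c) has not been decided for any irreducible building of dimension at least $2$. In this paper we answer (a) affirmatively for all uniform lattices, and (b) and (c) for all lattices.

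\subsection{}\label{setup} Throughout, $(W,S)$ is a Coxeter system whose irreducible components are affine, and $X$ is a building of type $(W,S)$ with set of chambers $\Ch$ and Weyl distance $\delta:\Ch\times\Ch\to W$. We assume that every panel of type $s$ has $q_s+1$ chambers, where $2\le q_s<\infty$. Let $S_0$ be obtained from $S$ by deleting one special node from each component, subject to the following rule:
\begin{itemize}
\item[$(*)$] in a component of type $\tilde A_1$ or $\tilde C_n$, the parameter $q_s$ of the deleted end node is at most that of the other end node.
\end{itemize}
Such a choice is always possible. Put $W_0=\langle S_0\rangle$. Let $V$ be the set of $S_0$-residues, that is, of special vertices of the chosen type, and let $v(c)\in V$ be the vertex of a chamber $c$. The kernel of an operator $y$ on $\ell^2(V)$ is $y(x,x')=\langle y\one_{x'},\one_x\rangle$.

Two vertices have a relative position $D\in W_0\backslash W/W_0$. Let $a_D$ be the operator whose kernel is the indicator function of the pairs in position $D$, and let $n_D$ be its row sum. These operators span the commutative \emph{spherical Hecke algebra} $\A$. Write $\fA$ for its norm closure and $A$ for its weak closure. Let $\Sigma$ be the spectrum of $\fA$, equipped with any compatible metric. We write $\hat a$ for the Gelfand transform of $a\in\fA$, and $p(Z)\in A$ for the spectral projection of a Borel set $Z\subset\Sigma$.

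A \emph{lattice} is a group $\G$ of type-preserving automorphisms of $X$ such that the stabilizers $\G_x$, $x\in V$, are finite and
$$\vol(\G)=\sum_{x\in\G\backslash V}|\G_x|^{-1}<\infty.$$
It is \emph{uniform} if $\G\backslash V$ is finite. Let $M$ be the commutant of $\G$ on $\ell^2(V)$. It is a finite von Neumann algebra containing $A$, and it is $L(\G)$ when $\G$ acts simply transitively on $V$. Denote by $E:M\to A$ the conditional expectation which preserves the natural trace (see \S\ref{trace}). Let $\M\subset M$ consist of the operators of finite propagation, and let $\fM$ be its norm closure. In the simply transitive case $\fM$ is the reduced $C^*$-algebra of $\G$.

\subsection{} Our first result says that a $\G$-invariant operator cannot be distinguished, in norm, from a Hecke operator on narrow spectral windows.
\smallskip

{\bf Theorem A.} {\it Let $\G$ be a uniform lattice, and let $y\in\fM$ satisfy $E(y)=0$. For each $\ve>0$ there is $\eta>0$ such that
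$$\|p(Z)\,y\,p(Z')\|<\ve$$
for all Borel sets $Z,Z'\subset\Sigma$ of diameter less than $\eta$. Consequently every character of $\fA$ extends to exactly one state of $\fM$.}
\smallskip

For $z\in\Sigma$ put $k_z(x,x')=\hat a_D(z)/n_D$, where $D$ is the position of $(x,x')$. This kernel is positive semidefinite, so there is a Hilbert space $H_z$ generated by vectors $\xi_x$, $x\in V$, with $\langle\xi_{x'},\xi_x\rangle=k_z(x,x')$. The \emph{tempered spherical representation} $\pi_z$ of $\G$ on $H_z$ is given by $\pi_z(\gamma)\xi_x=\xi_{\gamma x}$. The second result answers (a), with no exceptional parameters.
\smallskip

{\bf Theorem B.} {\it Let $\G$ be a uniform lattice. The representations $\pi_z$, $z\in\Sigma$, of $\G$ are irreducible and pairwise inequivalent.}
\smallskip

The main result answers (b) and (c). Here the lattice need not be uniform.
\smallskip

{\bf Theorem C.} {\it Let $\G$ be a lattice and let $k\ge1$. Every amenable von Neumann subalgebra of $M\otimes\Mat_k(\C)$ which contains $A\otimes1$ is contained in $A\otimes\Mat_k(\C)$. In particular, $A$ is maximal amenable in $M$, and it is a singular maximal abelian subalgebra.}
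\smallskip

The matrix form of Theorem C allows us to treat groups which rotate types.
\smallskip

{\bf Corollary D.} {\it For every $n\ge1$ and every $\tilde A_n$ group $\G$, the radial subalgebra of $L(\G)$ is maximal amenable, and hence singular.}
\smallskip

The case $n=1$ gives a new proof of Theorem \ref{free}.

\subsection{} The rule $(*)$ cannot be dropped. If $V$ consists of the vertices of smaller degree in a biregular tree, then $A$ has a minimal projection, so it is not maximal abelian in any ${\rm II}_1$ factor. We also point out that Theorem C concerns subalgebras which contain all of $A$. We do not decide whether Wen's stronger absorption theorem holds in higher rank.

\subsection{} The three theorems are proved by studying a single isometry $U$ of $\ell^2(V)$, the shift away from a fixed chamber at infinity. It is not $\G$-invariant. Put $P_n=U^nU^{*n}$. In \S3 we show that $U$ is a root of a monic polynomial with coefficients in $\A$. At every point of $\Sigma$ this polynomial has all its roots on the unit circle, and this forces narrow spectral subspaces of $A$ to lie almost inside the range of $P_n$ (Proposition \ref{window}). In \S4 we show that $P_nyP_n$ becomes small when $E(y)=0$, because long straight galleries equidistribute modulo $\G$ (Proposition \ref{small}). Theorems A and B are deduced in \S5, and Theorem C in \S6.

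Two of the techniques are borrowed. The link between operators which move along geodesics and Hecke polynomials underlies Ihara's formula \cite{Ih} and its ${\rm PGL}_3$ analogue by Kang and Li \cite{KL}. For $p$-adic groups, operator identities like Proposition \ref{root} are known as seed relations; see Boumasmoud \cite{Bo}. The use of central states to prove maximal amenability is due to Boutonnet and Carderi \cite{BC}; see also Ozawa \cite{Oz}.

\section{Hecke operators on $X$}

\subsection{The Iwahori--Hecke algebra} For $w\in W$ define an operator on $\ell^2(\Ch)$ by
$$T_w\one_c=\sum_{d\,:\,\delta(d,c)=w}\one_d .$$
The number of terms depends only on $w$ and is denoted by $q_w$. These operators span the Iwahori--Hecke algebra $\Hk$. They satisfy $T_w^*=T_{w^{-1}}$ and $(T_s-q_s)(T_s+1)=0$, and $T_wT_{w'}=T_{ww'}$ whenever $\ell(ww')=\ell(w)+\ell(w')$.

Each vertex in $V$ has $m_0=\sum_{w\in W_0}q_w$ chambers. The map $\iota f=m_0^{-1/2}f\circ v$ is an isometry from $\ell^2(V)$ to $\ell^2(\Ch)$, and
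$$\iota\iota^*=m_0^{-1}\sum_{w\in W_0}T_w\in\Hk,\qquad \A=\iota^*\Hk\,\iota .$$

\subsection{The spectrum of $\A$} Realize $W$ as a Euclidean reflection group in which $W_0$ is the stabilizer of the origin, and let $C_0$ be the fundamental alcove. Then $W=\Lambda\rtimes W_0$, where $\Lambda$ is the lattice of translations. Write $t_\mu\in W$ for the translation by $\mu\in\Lambda$, put $q_\mu=q_{t_\mu}$, and write $e^\mu$ for the corresponding element of the group algebra $\C[\Lambda]$. Let $\mathfrak c$ be the closed Weyl cone with apex $0$ which contains $C_0$, and put $\Lambda^+=\Lambda\cap\mathfrak c$. We regard elements of $\C[\Lambda]$ as functions on the compact torus $\mathbb T={\rm Hom}(\Lambda,U(1))$.

\begin{theorem}[Bernstein, Satake, Macdonald]\label{known} $ $
\begin{enumerate}
\item There is an algebra homomorphism $\theta:\C[\Lambda]\to\Hk$ with $\theta(e^\mu)=q_\mu^{-1/2}T_{t_\mu}$ for $\mu\in\Lambda^+$. It maps $\C[\Lambda]^{W_0}$ onto the center of $\Hk$, and $g\mapsto\iota^*\theta(g)\iota$ is an isomorphism from $\C[\Lambda]^{W_0}$ onto $\A$.
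\item Under the rule $(*)$ we have $\Sigma=\mathbb T/W_0$, and the Gelfand transform of $\iota^*\theta(g)\iota$ is $g$. There is a probability measure $\mathbf m$ on $\Sigma$, equivalent to the image of Haar measure, such that $a(x,x)=\int\hat a\,d\mathbf m$ for all $a\in\fA$ and $x\in V$.
\end{enumerate}
\end{theorem}

For (1) see \cite{Lu} and \cite{P1}. Part (2) is the standard case of Macdonald's Plancherel theorem \cite{Ma}, proved for arbitrary regular affine buildings by Parkinson \cite{P2}. The papers \cite{P1} and \cite{P2} treat irreducible buildings and use the full coweight lattice. The form above follows by restricting to $\Lambda$ and taking tensor products over the components.

Since $\theta(\hat a)$ commutes with $\iota\iota^*$, we have
\begin{equation}\label{central}
a\,\iota^*=\iota^*\theta(\hat a)\qquad(a\in\A).
\end{equation}

\subsection{The trace and the conditional expectation}\label{trace} For a $\G$-invariant function $f$ on $V$ put
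$$\Av_x f(x)=\frac1{\vol(\G)}\sum_{x\in\G\backslash V}\frac{f(x)}{|\G_x|}.$$
We shall use the mass transport identity. Let $Y$ and $Y'$ be $\G$-sets with finite stabilizers, and let $F$ be a $\G$-invariant function on $Y\times Y'$. Then
\begin{equation}\label{mtp}
\sum_{u\in\G\backslash Y}\frac1{|\G_u|}\sum_{u'\in Y'}F(u,u')=\sum_{u'\in\G\backslash Y'}\frac1{|\G_{u'}|}\sum_{u\in Y}F(u,u'),
\end{equation}
provided that $F\ge0$ or that one side converges absolutely. Indeed, both sides equal the sum of $F(u,u')/|\G_u\cap\G_{u'}|$ over the orbits of pairs.

By (\ref{mtp}), $\tau(y)=\Av_xy(x,x)$ is a faithful normal tracial state on $M$. The associated norm is given by $\|y\|_2^2=\Av_x\sum_{x'}|y(x,x')|^2$, and $E$ is the orthogonal projection onto $A$ for this norm.

We say that $y$ has \emph{propagation at most $R$} if, whenever $y(x,x')\ne0$, every chamber of $x$ is within gallery distance $R$ of every chamber of $x'$. Every bounded $\G$-invariant kernel of finite propagation defines an element of $\M$. By truncating kernels we see that $\M$ is $\|\cdot\|_2$-dense in $M$. The operators $a_D$ are pairwise orthogonal and $\|a_D\|_2^2=n_D$. Hence
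\begin{equation}\label{expect}
E(y)=\sum_Dn_D^{-1}\,\tau(ya_D^*)\,a_D\qquad(y\in\M),
\end{equation}
and the sum is finite. Thus $E(\M)=\A$ and $E(\fM)=\fA$. Put
$$\M^\circ=\{y\in\M: E(y)=0\}=\{y-E(y):y\in\M\}.$$
This space is norm dense in $\fM\cap\ker E$, and $\|\cdot\|_2$-dense in $\ker E$.

Let us also check that $k_z$ is positive semidefinite. For $a\in\fA$ and $(x,x')$ in position $D$ we have
$$a(x,x')=n_D^{-1}\tau(aa_D^*)=\int\hat a(z')\,\overline{k_{z'}(x,x')}\,d\mathbf m(z').$$
It suffices to let $\hat a\,d\mathbf m$ run through probability measures concentrating at $z$.

\section{The shift and its Hecke polynomial}

\subsection{Ancestors of a chamber} Identify $w\in W$ with the alcove $wC_0$. The \emph{positive side} of a wall is the side which contains a translate of $\mathfrak c$. Write $w\preceq w'$ if $w'$ is on the positive side of every wall separating it from $w$. This partial order is invariant under left multiplication by translations, and $t_\mu\preceq t_{\mu+\nu}$ for $\nu\in\Lambda^+$. Call a gallery of alcoves \emph{ascending} if each step crosses a wall to its positive side. Ascending galleries are minimal, and if $w\preceq w'$ then every minimal gallery from $w$ to $w'$ is ascending.

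Fix an apartment of $X$, identified with the Coxeter complex of $W$. Let $\rho:\Ch\to W$ be the retraction onto it centered at the chamber at infinity defined by $\mathfrak c$ (see \cite[Chapter 11]{AB}). We need only the following property of $\rho$.
\begin{quote}
Each panel of type $s$ is mapped onto a pair $\{w,ws\}$, and exactly one of its chambers is mapped to the larger of the two alcoves.
\end{quote}
We call that chamber the \emph{top} of the panel.

\begin{lemma}\label{ancestor} $ $
\begin{enumerate}
\item Let $d\in\Ch$ and $w\succeq\rho(d)$. There is a unique chamber $d^w$ with $\rho(d^w)=w$ and $\delta(d,d^w)=\rho(d)^{-1}w$. If $w'\succeq w$, then $(d^w)^{w'}=d^{w'}$.
\item If $u\preceq\rho(c)$ and $\delta(d,c)=u^{-1}\rho(c)$, then $\rho(d)=u$.
\item Suppose that $d$ and $d'$ are at gallery distance at most $R$, and that $w\succeq u$ for every alcove $u$ within distance $R$ of $\rho(d)$. Then $d^w=(d')^w$.
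\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a minimal gallery from $\rho(d)$ to $w$. It is ascending, so it lifts to a gallery from $d$ which moves at each step to the top of a panel. The lift has reduced type, so its endpoint has the required properties.

Conversely, a chamber with these properties is reached from $d$ by a gallery of the same type. The image of this gallery ends at $w$, so it cannot stutter, and it is the chosen gallery of alcoves. Every step therefore goes to the top of a panel, which proves uniqueness. The last assertion follows by concatenating ascending galleries.

(2) Reverse a minimal gallery from $u$ to $\rho(c)$, and take a gallery of this reversed type from $c$ to $d$. By induction, each step starts at the top of a panel, and so ends at a chamber mapped to the smaller alcove.

(3) By (1), if $w$ is above both alcoves in the image of a panel, then $c^w$ is the same for all chambers $c$ of the panel. Apply this to the panels of a gallery from $d$ to $d'$.
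\end{proof}

\subsection{The shift operators} The chambers of a vertex $x\in V$ are mapped by $\rho$ into a single coset $t_{h(x)}W_0$, where $h(x)\in\Lambda$. The largest alcove in this coset is $t_{h(x)}$. As in Lemma \ref{ancestor}(3), the chamber $d^{\,t_{h(x)}}$ is the same for all chambers $d$ of $x$. We denote it by $c(x)$. It is the unique chamber of $x$ mapped to $t_{h(x)}$.

For $\mu\in\Lambda^+$ define $\sigma_\mu:V\to V$ by
$$c(\sigma_\mu x)=c(x)^{\,t_{h(x)+\mu}}.$$
Lemma \ref{ancestor} gives $\sigma_\mu\sigma_\nu=\sigma_{\mu+\nu}$ and, for each $x_0\in V$,
\begin{equation}\label{fibre}
\{d\in\Ch:\delta(d,c(x_0))=t_\mu\}=\{c(x):\sigma_\mu x=x_0\}.
\end{equation}
In particular every fiber of $\sigma_\mu$ has $q_\mu$ elements. Therefore
$$U_\mu f=q_\mu^{-1/2}\,f\circ\sigma_\mu$$
is an isometry of $\ell^2(V)$. It has finite propagation, and $U_\mu U_\nu=U_{\mu+\nu}$.

For the rest of the paper fix $\la\in\Lambda$ in the interior of $\mathfrak c$, and set
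$$U=U_\la,\qquad P_n=U^nU^{*n},\qquad N=|W_0|.$$

\subsection{The Hecke polynomial} By Theorem \ref{known} there are $a_0,\dots,a_N\in\A$, with $a_N=1$, such that
\begin{equation}\label{poly}
\prod_{w\in W_0}(u-e^{w\la})=\sum_{i=0}^N\hat a_i\,u^i .
\end{equation}

\begin{proposition}\label{root} We have $\sum_{i=0}^Na_iU^i=0$.
\end{proposition}

\begin{proof} Define $J:\ell^2(V)\to\ell^2(\Ch)$ by $J\one_x=m_0^{1/2}\one_{c(x)}$. Then $\iota^*J=1$, and (\ref{fibre}) says that $\theta(e^\la)J=JU$. Hence $U^i=\iota^*\theta(e^{i\la})J$. Using (\ref{central}) we obtain
$$\sum_ia_iU^i=\iota^*\,\theta\Big(\sum_i\hat a_i\,e^{i\la}\Big)J .$$
The right hand side vanishes because $e^\la$ is a root of (\ref{poly}).
\end{proof}

\subsection{Narrow spectral windows} We need an elementary estimate, which holds for any isometry of a Hilbert space.

\begin{lemma}\label{isometry} Let $\zeta_1,\dots,\zeta_N$ be complex numbers of absolute value $1$, not necessarily distinct. For all $n,m\ge1$ and every vector $f$,
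$$\|(1-P_n)f\|\le 2^N\sqrt{n/m}\,\|f\|+m^N\Big\|\prod_{i=1}^N(U^*-\zeta_i)f\Big\| .$$
\end{lemma}

\begin{proof} For a vector $g$ put $g_j=(1-P_1)U^{*j}g$. Since $\|g_j\|^2=\|U^{*j}g\|^2-\|U^{*(j+1)}g\|^2$, we have
$$\sum_{j<n}\|g_j\|^2=\|(1-P_n)g\|^2\qquad\text{and}\qquad\sum_{j\ge0}\|g_j\|^2\le\|g\|^2 .$$
Consider the commuting contractions $B_i=m^{-1}\sum_{l=0}^{m-1}(\bar\zeta_iU^*)^l$. By the Cauchy--Schwarz inequality,
$$\|(B_ig)_j\|\le m^{-1}\sum_{l<m}\|g_{j+l}\|\le m^{-1/2}\|g\| .$$
Hence $\|(1-P_n)B_i\|\le\sqrt{n/m}$. On the other hand, $1-B_i=R_i(U^*-\zeta_i)$, where $R_i$ is a polynomial in $U^*$ of norm at most $m$. The lemma follows on applying $1-P_n$ to the identity
$$f=\sum_{i=1}^NB_i\prod_{j<i}(1-B_j)f+\prod_{i=1}^N(1-B_i)f .$$
\end{proof}

\begin{proposition}\label{window} For each $n\ge1$ and $\ve>0$ there is $\eta>0$ such that $\|(1-P_n)p(Z)\|<\ve$ for every Borel set $Z\subset\Sigma$ of diameter less than $\eta$.
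\end{proposition}

\begin{proof} Choose $z\in Z$. By Theorem \ref{known}(2), all roots of $\sum_i\hat a_i(z)u^i$ have absolute value $1$. Denote their complex conjugates by $\zeta_1,\dots,\zeta_N$. The adjoint of Proposition \ref{root} gives
$$\prod_i(U^*-\zeta_i)=\sum_iU^{*i}\big(\hat a_i(z)-a_i\big)^* .$$
By Lemma \ref{isometry}, for every $m\ge1$,
$$\|(1-P_n)p(Z)\|\le2^N\sqrt{n/m}+m^N\sum_i\sup_{z'\in Z}|\hat a_i(z)-\hat a_i(z')| .$$
First take $m$ large, and then use the uniform continuity of the functions $\hat a_i$.
\end{proof}

\section{Compressions of invariant operators}

\subsection{The transfer operator} Let $L^2(\G\backslash\Ch)$ be the space of $\G$-invariant functions on $\Ch$ which are square integrable when the orbit of $c$ is given mass $|\G_c|^{-1}$. The total mass is $m_0\vol(\G)$, which is finite. Define
$$(L\beta)(c)=q_\la^{-1}\sum_{d\,:\,\delta(d,c)=t_\la}\beta(d).$$
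For a bounded function $\beta$ on $\Ch$, let $[\beta]$ be the operator on $\ell^2(V)$ of multiplication by $x\mapsto\beta(c(x))$. It follows from (\ref{fibre}) that
\begin{equation}\label{transfer}
U^*[\beta]U=[L\beta].
\end{equation}

\begin{lemma}\label{mixing} If $\beta\in L^2(\G\backslash\Ch)$ is orthogonal to the constants, then $L^n\beta\to0$ in norm, and hence pointwise.
\end{lemma}

\begin{proof} A reduced word for $t_\la$ expresses $L$ as a product of $\ell=\ell(t_\la)$ operators $L_s$. Here $L_s$ averages over the $q_s$ other chambers of a panel of type $s$. Every $s\in S$ occurs in this product, because each component of $t_\la$ has infinite order, while the proper parabolic subgroups of an irreducible affine Weyl group are finite.

The operator $L_s$ is self-adjoint by (\ref{mtp}), and its spectrum is contained in $\{1,-1/q_s\}$. Since $(q_s+1)/(q_s-1)\le3$, it satisfies
$$\|f-L_sf\|^2\le3\big(\|f\|^2-\|L_sf\|^2\big).$$
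Applying the $\ell$ factors one at a time, we get
$$\|f-Lf\|^2\le3\ell\big(\|f\|^2-\|Lf\|^2\big).$$
We also see that a function fixed by $L$ is fixed by every $L_s$. Such a function is constant on each panel, and hence constant.

The sequence $\|L^nf\|$ is nonincreasing, so the last inequality shows that $L^n(1-L)f\to0$ for every $f$. As $L$ is a contraction, $\ker(1-L^*)=\ker(1-L)$. Therefore the range of $1-L$ is dense in the orthogonal complement of the constants, and the lemma follows.
\end{proof}

\subsection{An exact formula}

\begin{proposition}\label{formula} Let $y\in\M^\circ$. There are an integer $r\ge1$, a finite set $F\subset\Lambda$ with $r\la+F\subset\Lambda^+$, and bounded $\G$-invariant functions $\beta_\nu$ on $\Ch$, $\nu\in F$, each orthogonal to the constants, such that
\begin{equation}\label{bn}
b_n:=U^{*(n+r)}\,y\,U^{n+2r}=\sum_{\nu\in F}[L^n\beta_\nu]\,U_{r\la+\nu}\qquad\text{for all }n\ge0 .
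\end{equation}
\end{proposition}

\begin{proof} Suppose that $y$ has propagation at most $R$, and let $F=\{\nu\in\Lambda:\ell(t_\nu)\le R\}$. Since $\la$ is interior to $\mathfrak c$, we can choose $r$ so large that $\mu=r\la$ satisfies $\mu\pm F\subset\Lambda^+$, and $t_\mu\succeq w$ whenever $\ell(w)\le R$.

Assume that $y(x,x')\ne0$, and put $\nu=h(x')-h(x)$. The retraction does not increase distances, so $\nu\in F$. Lemma \ref{ancestor}(3), applied to $c(x)$, $c(x')$ and $w=t_{h(x)+\mu}$, gives
$$\sigma_{\mu-\nu}x'=\sigma_\mu x,\qquad\text{and hence}\qquad\sigma_{2\mu}x'=\sigma_{\mu+\nu}(\sigma_\mu x).$$
Conversely, the first of these equations forces $\nu=h(x')-h(x)$. Therefore
\begin{align*}
(U_\mu^*\,y\,U_{2\mu}f)(x_0)&=q_\mu^{-3/2}\sum_{\sigma_\mu x=x_0}\ \sum_{x'}y(x,x')f(\sigma_{2\mu}x')\\
&=q_\mu^{-3/2}\sum_{\nu\in F}\Big(\sum_{\sigma_\mu x=x_0}\ \sum_{\sigma_{\mu-\nu}x'=x_0}y(x,x')\Big)f(\sigma_{\mu+\nu}x_0).
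\end{align*}
In view of (\ref{fibre}), this is the case $n=0$ of (\ref{bn}), with
$$\beta_\nu(c)=q_\mu^{-3/2}q_{\mu+\nu}^{1/2}\sum_{\delta(d,c)=t_\mu}\ \sum_{\delta(d',c)=t_{\mu-\nu}}y(v(d),v(d')).$$
The general case follows from (\ref{transfer}), since $U$ commutes with $U_{\mu+\nu}$.

The retraction does not appear in the definition of $\beta_\nu$, and this function is bounded and $\G$-invariant. It remains to compute its mean. Put
$$a=m_0\,\iota^*\,T_{t_{\mu-\nu}}T_{t_\mu}^*\,\iota\in\A .$$
Then $a(x',x)$ is the number of triples $(c,d,d')$ with $v(d)=x$, $v(d')=x'$, $\delta(d,c)=t_\mu$ and $\delta(d',c)=t_{\mu-\nu}$. By (\ref{mtp}), applied to the variables $c$ and $x=v(d)$, the mean of $\beta_\nu$ is a constant multiple of
$$\Av_x\sum_{x'}y(x,x')\,a(x',x)=\tau(ya).$$
This is zero because $E(y)=0$.
\end{proof}

\subsection{Decay of the compressions} For a state $\psi$ on $B(\ell^2(V))$, not necessarily normal, write $\|b\|_\psi=\psi(b^*b)^{1/2}$. This seminorm satisfies $\|b'b\|_\psi\le\|b'\|\,\|b\|_\psi$.

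\begin{proposition}\label{small} Let $y\in\M^\circ$.
\begin{enumerate}
\item If $\G$ is uniform, then $\|P_nyP_n\|\to0$.
\item For any lattice $\G$, and any state $\psi$ on $B(\ell^2(V))$ which restricts to $\tau$ on $M$, we have $\|P_nyP_n\|_\psi\to0$.
\end{enumerate}
\end{proposition}

\begin{proof} Keep the notation of Proposition \ref{formula} and put $m=n+2r$. Then $\|b_n\|\le\|y\|$ and
$$P_myP_m=U^mU^{*r}\,b_n\,U^{*m}.$$
If $\G$ is uniform, there are only finitely many orbits of chambers. Thus $\|b_n\|\to0$ by (\ref{bn}) and Lemma \ref{mixing}, which proves (1).

For (2) it suffices to show that $\|b_nU^{*m}\|_\psi\to0$. If $K\subset V$ is a finite union of $\G$-orbits, let $e_K\in M$ be the projection onto $\ell^2(K)$. An operator of finite propagation maps $\ell^2(K)$ into $\ell^2(K')$ for another such set $K'$. So (\ref{bn}) and Lemma \ref{mixing} give $\|b_nU^{*i}e_K\|\to0$ for each fixed $i$. For $a\in A$ we have
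$$\|b_nU^{*i}a\|_\psi\le\|a\|\Big(\|b_nU^{*i}e_K\|+\|y\|\,\tau(1-e_K)^{1/2}\Big),$$
because $\|(1-e_K)a\|_\psi=\|(1-e_K)a\|_2$. Since $\tau(1-e_K)$ can be made arbitrarily small,
\begin{equation}\label{fixedpower}
\lim_{n\to\infty}\ \sup_{a\in A,\ \|a\|\le1}\|b_nU^{*i}a\|_\psi=0\qquad\text{for each }i .
\end{equation}

We now reduce $U^m$ to powers below $N$. Let $\sum_{i<N}\hat a_{m,i}u^i$, where $a_{m,i}\in\A$, be the remainder of $u^m$ on division by the monic polynomial (\ref{poly}). The relation in Proposition \ref{root} may be multiplied on the left by elements of $\A$ and on the right by powers of $U$. Hence
$$U^m=\sum_{i<N}a_{m,i}U^i .$$
For $\eta>0$ let $Z_\eta\subset\Sigma$ be the set on which the $N$ roots of (\ref{poly}) are at mutual distance at least $\eta$. These roots have absolute value $1$, so Lagrange interpolation bounds $\|a_{m,i}\,p(Z_\eta)\|$ independently of $m$. By (\ref{fixedpower}),
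$$\|b_nU^{*m}p(Z_\eta)\|_\psi\le\sum_{i<N}\|b_nU^{*i}a_{m,i}^*\,p(Z_\eta)\|_\psi\longrightarrow0 .$$
Consequently
$$\limsup_{n\to\infty}\|b_nU^{*m}\|_\psi\le\|y\|\,\mathbf m(\Sigma\smallsetminus Z_\eta)^{1/2}.$$
The elements $w\la$, $w\in W_0$, are distinct, so the roots are distinct almost everywhere on $\mathbb T$. By Theorem \ref{known}(2), the right hand side tends to $0$ with $\eta$.
\end{proof}

\section{Proofs of Theorems A and B}

In this section $\G$ is uniform.

\subsection{Proof of Theorem A} By density we may assume that $y\in\M^\circ$. For any projections $p,p'$ and any $n$,
$$\|p\,y\,p'\|\le\|P_nyP_n\|+\|y\|\big(\|(1-P_n)p\|+\|(1-P_n)p'\|\big).$$
Choose $n$ by Proposition \ref{small}(1), and then $\eta$ by Proposition \ref{window}. This proves the norm estimate. We record a consequence.

\begin{corollary}\label{functional} Let $z,z'\in\Sigma$, and let $\psi$ be a bounded linear functional on $\fM$ such that
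$$\psi(a'ya)=\hat a'(z')\,\hat a(z)\,\psi(y)\qquad(a,a'\in\A,\ y\in\M).$$
Then $\psi(y)=\psi(1)\,\widehat{E(y)}(z)$ for all $y\in\fM$. If $z\ne z'$, then $\psi=0$.
\end{corollary}

\begin{proof} The hypothesis extends by continuity to $a,a'\in\fA$ and $y\in\fM$. Suppose that $E(y)=0$. Take $0\le\hat a,\hat a'\le1$ with $\hat a(z)=\hat a'(z')=1$ and with supports of small diameter. Then $|\psi(y)|\le\|\psi\|\,\|a'ya\|$ is arbitrarily small, so $\psi(y)=0$. Thus $\psi=\psi\circ E$. Both assertions now follow from the equalities $\psi(a)=\hat a(z)\psi(1)=\hat a(z')\psi(1)$ for $a\in\fA$.
\end{proof}

A state of $\fM$ which extends the character $z$ satisfies the hypothesis with $z'=z$, by the Cauchy--Schwarz inequality. It is therefore equal to the state
$$\varphi_z(y)=\widehat{E(y)}(z).$$
This completes the proof of Theorem A.

\subsection{Proof of Theorem B} By (\ref{expect}),
\begin{equation}\label{phiz}
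\varphi_z(y)=\Av_x\sum_{x'}y(x,x')\,k_z(x,x')\qquad(y\in\M).
\end{equation}
Consider the Hilbert space of $\G$-equivariant maps $f:V\to H_z$, with $\|f\|^2=\Av_x\|f(x)\|^2$. The formula
$$(yf)(x)=\sum_{x'}y(x,x')f(x')$$
defines an action of $\M$ on this space, which preserves adjoints by (\ref{mtp}). The map $\xi:x\mapsto\xi_x$ is a unit vector, and $\langle y\xi,\xi\rangle=\varphi_z(y)$ by (\ref{phiz}). It follows that $\|y\xi\|\le\|y\|$, and that $a\xi=\hat a(z)\xi$ for $a\in\A$. Define $\xi'$ in the same way for $z'\in\Sigma$.

Let $\Phi:H_z\to H_{z'}$ be a bounded operator intertwining $\pi_z$ and $\pi_{z'}$. Acting pointwise on maps, it commutes with $\M$. So the functional
$$\psi(y)=\langle\Phi y\xi,\xi'\rangle=\Av_x\sum_{x'}y(x,x')\,\langle\Phi\xi_{x'},\xi'_x\rangle$$
extends to a bounded functional on $\fM$ which satisfies the hypothesis of Corollary \ref{functional}. Apply the corollary to the operators $y$ whose kernel is the indicator function of a $\G$-orbit in $V\times V$.

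If $z\ne z'$, we find that $\langle\Phi\xi_{x'},\xi'_x\rangle=0$ for all $x,x'$, so $\Phi=0$. If $z=z'$, we find that $\langle\Phi\xi_{x'},\xi_x\rangle=\psi(1)\langle\xi_{x'},\xi_x\rangle$, so $\Phi$ is a scalar. This proves Theorem B.

\section{A proof of Theorem C}

\subsection{Central states} Let $\G$ be any lattice. Put
$$H=\ell^2(V)\otimes\C^k,\qquad M_k=M\otimes\Mat_k(\C),\qquad\tau_k=\tau\otimes{\rm tr},$$
where ${\rm tr}$ is the normalized trace. We identify an operator $b$ on $\ell^2(V)$ with $b\otimes1$.

Let $Q\subset M_k$ be an amenable von Neumann subalgebra containing $A$. Since $Q$ is injective, the trace-preserving conditional expectation $M_k\to Q$ extends to a unital completely positive map $B(H)\to Q$. This map is the identity on $Q$, so it is a $Q$-bimodule map. Composing it with $\tau_k$ gives a state $\varphi$ on $B(H)$ such that
\begin{equation}\label{hyper}
\varphi|_{M_k}=\tau_k\qquad\text{and}\qquad\varphi(gb)=\varphi(bg)\quad(g\in Q,\ b\in B(H)).
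\end{equation}

\begin{lemma}\label{support} For every $n\ge1$ and every $g\in Q$ we have $\varphi(g^*(1-P_n)g)=0$.
\end{lemma}

\begin{proof} Partition $\Sigma$ into finitely many Borel sets $Z_j$, and put $p_j=p(Z_j)\in Q$. By (\ref{hyper}),
$$\varphi(1-P_n)=\varphi\Big(\sum_jp_j(1-P_n)p_j\Big)\le\max_j\|(1-P_n)p_j\|^2 .$$
By Proposition \ref{window}, the right hand side is arbitrarily small for a fine enough partition. Thus $\varphi(1-P_n)=0$. Using (\ref{hyper}) again, together with the Cauchy--Schwarz inequality, we get $\varphi(g^*(1-P_n)g)=\varphi(gg^*(1-P_n))=0$.
\end{proof}

\subsection{Proof of Theorem C} Let $g\in Q$, $y\in\M^\circ$ and $e\in\Mat_k(\C)$. Then
$$\tau_k\big(g^*(y\otimes e)\big)=\varphi\big(g^*(1-P_n)(y\otimes e)\big)+\varphi\big(g^*P_n(y\otimes e)(1-P_n)\big)+\varphi\big(g^*(1\otimes e)P_nyP_n\big).$$
The first two terms vanish by Lemma \ref{support} and the Cauchy--Schwarz inequality. The third is at most $\|g\|\,\|e\|\,\|P_nyP_n\|_\psi$ in absolute value, where $\psi$ is the restriction of $\varphi$ to $B(\ell^2(V))$. It tends to $0$ by Proposition \ref{small}(2).

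Hence $g$ is orthogonal to $\M^\circ\otimes\Mat_k(\C)$. As $\M^\circ$ is $\|\cdot\|_2$-dense in $\ker E$, every matrix entry of $g$ lies in $A$. This proves that $Q\subset A\otimes\Mat_k(\C)$.

For $k=1$ we conclude that $A$ is maximal amenable. If a unitary $u\in M$ normalizes $A$, then $A$ and $u$ generate an amenable algebra, and so $u\in A$. Therefore $A$ is singular and maximal abelian.

\subsection{Proof of Corollary D} Let $\G$ be an $\tilde A_n$ group. All the parameters $q_s$ are equal, so $(*)$ holds. Let $V_j$ be the set of vertices of type $j$. The type-preserving subgroup of $\G$ is a uniform lattice, and we let $M$ and $A$ be the algebras attached to it and to $V=V_0$. Realize $L(\G)$ as the commutant of $\G$ on $\bigoplus_j\ell^2(V_j)$, and denote its radial subalgebra by $\widetilde A$.

The operator $A_1$ is normal. The restriction of $A_1^*A_1$ to $\ell^2(V_0)$ is a nonzero element of $\A$. Its Gelfand transform is a nonzero trigonometric polynomial, so this restriction is injective by Theorem \ref{known}(2). As $\G$ permutes the types transitively, $A_1$ is injective. Its polar part is thus a unitary $u\in\widetilde A$, which maps $\ell^2(V_j)$ onto $\ell^2(V_{j+1})$. Use $1,u,\dots,u^n$ to identify $\bigoplus_j\ell^2(V_j)$ with $\ell^2(V_0)\otimes\C^{n+1}$. Then
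$$L(\G)\subset M\otimes\Mat_{n+1}(\C).$$

The operators $A_1,\dots,A_n$ generate the algebra of all Hecke operators on the full vertex set \cite{Ca}. So each $a\in\A$ is the restriction of a type-preserving element of $\widetilde A$. That element commutes with $u$, and therefore equals $a\otimes1$. Taking weak closures, we get $A\otimes1\subset\widetilde A$.

Now let $Q$ be amenable with $\widetilde A\subset Q\subset L(\G)$, and let $g\in Q$. By Theorem C, the matrix entries $g_{ij}$ of $g$, $0\le i,j\le n$, lie in $A$. The element
$$g-\sum_{i=0}^nu^i(g_{i0}\otimes1)$$
of $L(\G)$ vanishes on $\ell^2(V_0)$. It commutes with $\G$, so it is zero. Hence $g\in\widetilde A$, which proves Corollary D.

\end{document}
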